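\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{On the complex structures on the six sphere with a meromorphic function}
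\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex structure on $S^6$ with a non-constant meromorphic function is a fibration by complex two-tori over $\CP^1$, and that these structures form an open subset of the space of all complex structures. More generally, a compact complex threefold with $b_2=0$ and a non-constant meromorphic function has Euler characteristic $0$ or $2$, and in the second case it is a rational homology sphere fibered by tori. In particular, every complex structure on a connected sum of two or more copies of $S^3\times S^3$ has only constant meromorphic functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal J(S^6)$ be the space of almost complex structures on the oriented six--sphere, and let $\cC(S^6)$ be the subspace of integrable ones, with the $C^\infty$ topology. Ferlengez, Granja and Milivojevi\'c \cite{FGM} computed the homotopy groups of the first space. Part of the motivation for such work is to learn about the second \cite{GM}, which was not known to be non-empty until the construction of Alp\"oge and Claude \cite{AC}; see Engel's account \cite{E}. Further examples followed in \cite{LR,V1,V2,V3}. All of these are holomorphic fibrations over $\CP^1$ whose smooth fibers are complex two-tori. In particular they have non-constant meromorphic functions.

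Such examples had been thought impossible. Campana, Demailly and Peternell \cite{CDP98} asserted that a compact complex threefold with $b_2=0$ and a non-constant meromorphic function has Euler characteristic zero. After a gap was found, they asserted the case of $S^6$ again in \cite{CDP20}. Both assertions are refuted by \cite{AC}. Two partial results are unaffected: the case of a function with points of indeterminacy \cite{CDP20,LRS}, and the theorem of Honda and Viaclovsky \cite{HV} that a threefold with $b_1=b_2=0$ and non-zero Euler characteristic has no holomorphic map onto a surface. This leaves open which threefolds with $b_2=0$ can have meromorphic functions, and whether the tori are forced.

Our main result, Theorem \ref{main}, is the correct form of the assertion of \cite{CDP98}. If a compact complex threefold $X$ with $b_2=0$ has a non-constant meromorphic function, then
$$ e(X)=0 \quad\text{or}\quad e(X)=2. $$
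In the second case $X$ is a rational homology sphere, and all its meromorphic functions come from one holomorphic map $X\to\CP^1$. The smooth fibers of this map are complex tori, and exactly one fiber has non-zero Euler characteristic. So these features of the Alp\"oge--Claude example are shared by every complex structure on $S^6$ with a non-constant meromorphic function. It also follows that the connected sums of $k\geq 2$ copies of $S^3\times S^3$ have no such function, whatever the complex structure.

From \cite{CDP98,CDP20} we take the idea of computing $e(X)$ by Riemann--Roch after twisting with a generic topologically trivial line bundle, and the division into cases by the type of the general fiber. We use none of their results. Their vanishing argument fails at certain irreducible fibers, and our new step is to compute what such a fiber contributes. The periods of the nearby fibers give a torus action on a neighborhood of it. The contribution is the Euler characteristic of the fixed set, which consists of points and curves of genus at most one.

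We then return to $\cC(S^6)$ and prove that the structures with a non-constant meromorphic function form an open subset (Theorem \ref{open}). This is the opposite of the behavior of tori and K3 surfaces, which lose their meromorphic functions under a generic small deformation. We do not determine which monodromy representations occur, and we do not address the existence of complex structures on $S^6$ without non-constant meromorphic functions.

\subsection*{Notation and conventions}
A \emph{threefold} is a compact connected complex manifold of dimension three. Bundles are holomorphic. We write $e$ for the topological and $\chi$ for the holomorphic Euler characteristic. A \emph{fibration} $f\colon X\to C$ is a proper surjective holomorphic map onto a smooth curve, with connected fibers $X_y$. Fibers are taken with their multiplicities, and are called irreducible if their support is. A \emph{tube} about $X_y$ is the preimage $U$ of a small disc centered at $y$, with coordinate $z$. We put $U^*=U\setminus X_y$ and write $A$ for the monodromy about $y$.

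\section{Divisors on threefolds with $b_2=0$}

In Sections 2--4, $X$ is a threefold with $b_2(X)=0$. Then $b_4(X)=0$ as well, so the first two Chern classes of any vector bundle $B$ are torsion. The Riemann--Roch formula becomes $\chi(X,B)=\frac12c_3(B)[X]$, and this number is unchanged when $B$ is twisted by a line bundle. Thus for every line bundle $L$,
\begin{equation}\label{rr}
\chi(T_X\otimes L)=-\chi(\Omega^1_X\otimes L)=\tfrac12e(X),\qquad \sum_p(-1)^p\chi(\Omega^p_X\otimes L)=e(X).
\end{equation}

The line bundles $L_\eta=\exp(2\pi i\eta)$, for $\eta\in H^1(X,\cO)$, form a holomorphic family. Since $H^2(X;\Z)$ is finite, every line bundle has a positive power in this family. A property holds for \emph{generic} $L$ if it holds for $L_\eta$ with $\eta$ outside a proper closed analytic subset.

Let $D$ be either $X$ or a reduced irreducible divisor. We say that $D$ is \emph{cut} by a line bundle $N$ on $X$ if $N|_D$ has a section which has a zero but does not vanish identically. For instance, if $D$ meets another irreducible divisor $D'$, it is cut by $\cO(D')$.

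\begin{lemma}\label{cut}
Let $G$ be either $X$ or an effective divisor, and let $B$ be a vector bundle on $X$.
\begin{enumerate}
\item If every irreducible component of $G$ is cut by $N$, then $H^0(G,B\otimes N^{-k})=0$ for large $k$.
\item If every irreducible component of $G$ is cut by some line bundle, then $H^0(G,B\otimes L)=0$ for generic $L$. If $G$ is a divisor, then all the groups $H^q(G,B\otimes L)$ vanish for generic $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\cO_G$ has a finite filtration whose quotients are line bundles on $X$ restricted to reduced components of $G$. For the statements about $H^0$ we may therefore assume that $G$ is reduced and irreducible. Let $\sigma$ be a section of $N|_G$ as in the definition. Multiplication by $\sigma^k$ identifies the spaces $H^0(G,B\otimes N^{-k})$ with a decreasing sequence of subspaces of the finite-dimensional space $H^0(G,B)$. A section lying in all of them vanishes near a zero of $\sigma$, by Krull's intersection theorem, and so vanishes identically. This proves (1). Arbitrarily large powers of $N^{-1}$ are of the form $L_\eta$, so semicontinuity gives the first claim in (2).

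If $G$ is a divisor, Serre duality on $G$ now gives the generic vanishing of $H^2$. That of $H^1$ follows, because $\chi(G,B\otimes L)=\chi(X,B\otimes L)-\chi(X,B\otimes L(-G))=0$.
\end{proof}

The first assertion of the next proposition is the case of indeterminacy treated in \cite{CDP20,LRS}. We need the second as well, and we prove the two together.

\begin{prop}\label{nobase}
Suppose that $e(X)\neq0$. Then every meromorphic function $g$ on $X$ is a holomorphic map to $\CP^1$, and $g$ is constant on every irreducible divisor.
\end{prop}

\begin{proof}
Suppose not. Write $g=s_0/s_1$, where $s_0,s_1$ are sections of a line bundle $M$ with no common divisor of zeros. For $c\in\CP^1$ let $s_c$ be the corresponding linear combination and $G_c$ its divisor. We define a line bundle $N$ with sections $\sigma_c$ as follows.
\begin{itemize}
\item If $g$ has a point of indeterminacy $x$, put $N=M$ and $\sigma_c=s_{c'}$ for some $c'\neq c$.
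\item Otherwise $g$ is non-constant on an irreducible divisor $D$. Put $N=\cO(D)$ and let $\sigma_c$ be the section defining $D$.
\end{itemize}
In both cases $\sigma_c$ does not vanish identically on any component of $G_c$.

Let $\mu\colon\widehat X\to X$ resolve the indeterminacy of $g$, and let $\widehat X\to\widehat C\to\CP^1$ be the Stein factorization. The support of $G_c$ is the union of the images of the fibers of $\widehat X\to\widehat C$ over the points above $c$. The compact analytic set $\mu^{-1}(x)$, respectively $\mu^{-1}(D)$, maps onto $\CP^1$ and hence onto $\widehat C$, so it meets all these connected fibers. Therefore $\sigma_c$ has a zero on every connected component of $G_c$. It follows that every irreducible component of $G_c$ is cut, either by $N$ or by another component. For $c$ outside a finite set $S_0$ the fibers in question are smooth, hence irreducible, and then every component of $G_c$ is cut by $N$.

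Fix a vector bundle $B$ and put $B'=B^*\otimes K_X\otimes M$. By Lemma \ref{cut}(2) we can choose $L$ with $H^0(G_c,B'\otimes L)=0$ for all $c\in S_0$. The sets
$$ \Sigma_k=\{c\in\CP^1 : H^0(G_c,B'\otimes L\otimes N^{-k})\neq0\},\qquad k\geq0, $$
are closed and analytic. They decrease with $k$, since $\sigma_c$ is not a zero divisor on $G_c$. Their intersection is empty by Lemma \ref{cut}(1) and the choice of $L$. Hence some $\Sigma_k$ is empty. Multiplying by powers of $s_{c'}$, we get $H^0(G_c,B'\otimes L\otimes N^{-k}\otimes M^{-j})=0$ for all $c$ and all $j\geq0$. By Serre duality,
$$ H^2(G_c,B_j)=0,\qquad\text{where } B_j=B\otimes L^{-1}\otimes N^k\otimes M^j. $$

Thus $s_c\colon H^2(X,B_{j-1})\to H^2(X,B_j)$ is surjective for all $c$ and all $j\geq1$. For large $j$ the two spaces have the same dimension, and we have a pencil of square matrices with no singular member. This is possible only if the spaces are zero. Fix such a $j$. For generic $L'$ we have $H^2(X,B_j\otimes L')=0$ by semicontinuity, and $H^0(X,B_j\otimes L')=0$ by Lemma \ref{cut}(2). Hence $\chi(X,B)\leq0$. Taking $B=T_X$ and $B=\Omega^1_X$ in \eqref{rr} gives $e(X)=0$, a contradiction.
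\end{proof}

\section{The smooth fibers}

In this section and the next we assume that $e(X)\neq0$ and that $X$ has a non-constant meromorphic function. By Proposition \ref{nobase} its Stein factorization is a fibration
$$ f\colon X\to C. $$
Every irreducible divisor lies in a fiber of $f$, and every meromorphic function is pulled back from $C$. Let $C^\circ\subset C$ be the set of regular values. Fix a point $\infty\in C^\circ$, and let $F$ be any other smooth fiber.

For the next lemma, compare \cite[\S3]{V2}.

\begin{lemma}\label{xi}
There is a class $\xi\in H^1(X\setminus X_\infty;\Z)$ with the following properties.
\begin{enumerate}
\item Its value on a meridian of $X_\infty$ is non-zero.
\item Its image in $H^1(X\setminus X_\infty,\cO)$ is the restriction of a class $\eta\in H^1(X,\cO)$.
\item Its restriction to $F$ is non-zero and invariant under monodromy.
\end{enumerate}
\end{lemma}

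\begin{proof}
Choose $r>0$ and $\eta$ with $\cO(rX_\infty)\cong L_\eta$. The canonical section trivializes this bundle away from $X_\infty$, so there $\eta$ is the image of an integral class $\xi$. Locally $\xi$ is the monodromy of the logarithm of that section, divided by $\pm2\pi i$, so its value on a meridian is $\pm r$. The class $\xi|_F$ is invariant, because $\xi$ is defined on $X\setminus X_\infty$ and there is no monodromy about $\infty$.

If $\xi|_F=0$, then over $C^\circ\setminus\{\infty\}$ we have $\xi=f^*\xi_0$ for a class $\xi_0$ on the base. Now $\xi$ vanishes on the meridians of the components of the singular fibers, so $\xi_0$ vanishes on a small loop about each critical value. It then vanishes on a small loop about $\infty$, which contradicts (1).
\end{proof}

We will use the monodromy theorem in the following form. If $\cV$ is a local system on a tube $U$, then $A$ is quasi-unipotent on $H^*(F;\cV)$. Indeed, after blowing up we may assume that the central fiber has normal crossings. Then a power of the monodromy acts trivially on the nearby cycle sheaves $R^q\psi(\cV)=R^q\psi(\C)\otimes\cV$, and the spectral sequence of nearby cycles gives the claim.

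\begin{prop}\label{types}
The smooth fibers of $f$ are complex tori, bielliptic surfaces, or (primary or secondary) Kodaira surfaces.
\end{prop}

\begin{proof}
The normal bundle of $F$ is trivial, so $c_1(F)$ is torsion and $c_2(F)=0$. In particular $F$ is minimal and is neither rational nor ruled. Each of the listed types is preserved by deformation, so we may choose $F$ outside a countable set of fibers.

By Grauert's base change theorem, we may then assume that for every $m\in\Z$, every section of $K_F^m$ extends to a section of $K_X^m\otimes f^*H$ for some ample $H$. The divisor of such an extension is contained in fibers. Hence a non-zero section of $K_F^m$ has no zeros. This excludes positive Kodaira dimension. It also excludes Hopf surfaces, on which some $K^{-m}$ has a non-zero section with zeros.

By the classification of surfaces \cite{BHPV}, $F$ is either of one of the listed types, or of class VII with $b_2=0$. A surface of the latter kind is a Hopf surface or an Inoue surface \cite{T}. It remains to exclude Inoue surfaces.

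An Inoue surface has $b_1=1$ and fundamental group $\Gamma\rtimes\Z$, where the generator of $\Z$ acts on $H^1(\Gamma;\R)$ with a real eigenvalue $\alpha>1$ \cite{I}. For $s\in\R$ let $\cV$ be the rank one local system on $X\setminus X_\infty$ with monodromy $\exp(s\xi)$. Since $\xi|_F\neq0$, the Wang sequence shows that $H^1(F;\cV)\neq0$ for some $s\neq0$. These spaces form a local system on $C^\circ\setminus\{\infty\}$. Its monodromy about $\infty$ is a scalar of modulus different from $1$, by Lemma \ref{xi}(1). Its monodromy about each critical value is quasi-unipotent. But the product of the determinants of all the local monodromies is $1$, a contradiction.
\end{proof}

In each remaining case the identity component $\Aut^0(F)$ is a compact complex torus acting with finite stabilizers. It is $F$ itself in the first case, and an elliptic curve in the others. These groups form a holomorphic family of tori over $C^\circ$, whose bundle of Lie algebras is $f_*T_{X/C}$. Let $\Lambda$ be the local system of their lattices. A local section $a$ of $\Lambda_\R$ gives a holomorphic vector field $Y_a$ tangent to the fibers, which we call a \emph{period}. Its flow for real time $s$ is translation by $sa$. We extend $a\mapsto Y_a$ complex linearly to $\Lambda_\C$.

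\begin{lemma}\label{harmonic}
Let $E$ be a real local system of rank two on $C^\circ$, with a map $a\mapsto Y_a$ to the holomorphic sections of a line bundle which is an $\R$-linear isomorphism at every point. Suppose that the monodromy has determinant one and fixes a non-zero vector or covector. Then the monodromy is trivial, and the induced complex structure on $E$ is constant.
\end{lemma}

\begin{proof}
The invariant area form identifies $E$ with its dual, so there is an invariant vector $a\neq0$. Locally choose a flat section $a'$ with $a\wedge a'=1$, and write $Y_{a'}=\tau Y_a$. The function $\tau$ is holomorphic and is well defined up to real constants. So $\operatorname{Im}\tau$ is a harmonic function on $C^\circ$ without zeros. Since $C^\circ$ is a compact Riemann surface with finitely many punctures, this function is constant. Hence $\tau$ is locally constant. The monodromy is then complex linear and fixes $a$, so it is trivial.
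\end{proof}

\begin{lemma}\label{invariants}
For every local monodromy $A$ we have $\Lambda^A\neq0$. If the smooth fibers are not tori, then $\Lambda$ has trivial monodromy and $\Lambda_\R$ has constant complex structure.
\end{lemma}

\begin{proof}
For tori and bielliptic surfaces the orbit map identifies $\Lambda_\Q$ with $H_1(F;\Q)$, so $\xi$ is a non-zero invariant covector. The canonical cover of a Kodaira surface is a principal elliptic bundle over an elliptic curve. The Chern class of this bundle is a non-zero vector in $\Lambda_\Q$, and it is invariant because it is determined by the complex structure. In all cases $A$ has the eigenvalue $1$. When $\Lambda$ has rank two, Lemma \ref{harmonic} applies.
\end{proof}

\section{Torus actions near an irreducible fiber}

Let $X_y$ be an irreducible fiber and $U$ a tube about it. For $a\in\Lambda^A$ the period $Y_a$ is single valued on $U^*$ and generates a circle action there.

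\begin{prop}\label{extend}
The bundle $K_U$ is torsion, and for each $a\in\Lambda^A$ the vector field $Y_a$ extends holomorphically to $U$.
\end{prop}

\begin{proof}
The bundle $K_U^{12}$ is trivial on the smooth fibers. A generator of $f_*K_U^{12}$ therefore has as its divisor a multiple of the reduction of $X_y$. A positive multiple of that reduction is the divisor of $z$, so $K_U$ is torsion.

The second assertion can be checked on a finite unramified cover of $U$, to which the circle action lifts after $a$ is replaced by a multiple. Passing to such a cover and taking the Stein factorization, we may assume that $U$ has a nowhere vanishing holomorphic $3$-form $\Theta$. The central fiber may now be reducible. It suffices to show that $\iota_{Y_a}\Theta$ extends holomorphically.

By semistable reduction \cite{KKMS}, there are a base change $z=w^n$, a smooth threefold $W$ with a fibration $h\colon W\to\Delta$ over the $w$-disc, and a proper map $\rho\colon W\to U$, such that $W_0=h^{-1}(0)$ is a reduced normal crossing divisor and $W\setminus W_0$ is the base change of $U^*$. Write $\Omega^\bullet_{\log}=\Omega^\bullet_{W/\Delta}(\log W_0)$. By Steenbrink \cite[(2.18), (2.20)]{S}, the sheaves $\cH^q=R^qh_*\Omega^\bullet_{\log}$ are locally free, and their Gauss--Manin connections are logarithmic with nilpotent residue. These statements need no K\"ahler hypothesis. Thus $\cH^q$ is Deligne's canonical extension of the local system $H^q(F;\C)$.

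Since $W_0$ is reduced, $\rho^*\Theta=dw\wedge\omega$ for a section $\omega$ of $\Omega^2_{\log}$. It defines a section $[\omega]$ of $\cH^2$. On the smooth fibers, $\beta=\iota_{Y_a}\omega$ is a holomorphic $1$-form, closed because the fibers are compact surfaces. Its class is the image of $[\omega]$ under the map $H^2(F;\C)\to H^1(F;\C)$ given by pulling back along the action $S^1\times F\to F$ and integrating over $S^1$. This is a morphism of local systems, so it extends to the canonical extensions. Hence $[\beta]$ is a section of $\cH^1$.

Consider the exact sequence
$$ h_*(\Omega^1_{\log})_{\mathrm{closed}}\longrightarrow\cH^1\longrightarrow R^1h_*\cO_W. $$
The image of $[\beta]$ in the last sheaf vanishes for $w\neq0$. That sheaf has no torsion, because $H^0(W_0,\cO)=\C$. So $[\beta]$ is the class of a section of $\Omega^1_{\log}$. A holomorphic $1$-form on a smooth fiber is determined by its class, so this section is $\beta$. It follows that
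$$ \rho^*(\iota_{Y_a}\Theta)=-w\,\frac{dw}{w}\wedge\beta $$
is holomorphic on $W$.

Over a general point of a component of the central fiber of $U$, the map $\rho$ has the form $(v,x_1,x_2)\mapsto(v^k,x_1,x_2)$. A form whose pullback by such a map is holomorphic is itself holomorphic. So $\iota_{Y_a}\Theta$ extends outside a set of codimension two, and hence everywhere.
\end{proof}

The extended vector fields are tangent to the compact fibers, so they are complete. They generate a non-trivial holomorphic action on $U$ of the compact torus
$$ \T=\Lambda^A_\R/\Lambda^A. $$
Its fixed set $Z_y$ is a compact complex submanifold contained in $X_y$, and $e(Z_y)=e(X_y)$. It is empty if $X_y$ is smooth.

\begin{lemma}\label{fixed}
\begin{enumerate}
\item Every component of $Z_y$ is a point or a curve of genus at most one. In particular $e(X_y)\geq0$.
\item If $Y_{a'}=iY_a$ for some non-zero $a,a'\in\Lambda^A_\R$, then $Z_y$ is empty.
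\item If $Z_y$ is not empty, then the orbit map $\Lambda^A\to H_1(U;\Z)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A trivializing section of a power of $K_U$ is $\T$-invariant. Indeed, on a smooth fiber $\T$ acts through $\Aut^0(F)$, which has no non-trivial holomorphic characters. Hence the three weights at a fixed point add up to zero. They are not all zero, so no component of $Z_y$ is a surface.

Let $R$ be a component which is a curve of genus $g$. Its normal bundle is a sum $N_+\oplus N_-$ of line bundles with opposite non-zero weights. Since $K_U$ has degree zero on $R$, we have $\deg(N_+\otimes N_-)=2g-2$. The function $z$ is invariant and vanishes on $R$. Its leading term in the normal direction is a non-zero invariant section of a positive symmetric power of the conormal bundle. That is, it is a section of $(N_+\otimes N_-)^{-j}$ for some $j\geq1$. Therefore $2g-2\leq0$.

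(2) At a fixed point the action is linearizable, and the linear parts of $Y_a$ and $Y_{a'}$ are diagonalizable with imaginary eigenvalues. If $Y_{a'}=iY_a$, these eigenvalues vanish. Then $Y_a=0$, which is false.

(3) All orbit maps $\T\to U$ are homotopic, and one of them is constant.
\end{proof}

\begin{prop}\label{sum}
We have $e(X)=\sum e(X_y)$, where the sum is over the irreducible fibers only.
\end{prop}

\begin{proof}
Let $\eta$ be as in Lemma \ref{xi} and let $s$ be an irrational real number. Let $F'\to F$ be the canonical cover, so that $F'$ is a torus or a primary Kodaira surface. On $F'$ the bundle $L_{s\eta}$ is flat and unitary, with non-trivial holonomy $\exp(2\pi is\xi)$. By the maximum principle it has no sections, and neither has its dual. Since $K_{F'}$ is trivial and $\chi(\cO_{F'})=0$, it has no cohomology at all. The pullback of $\Omega_X^p$ to $F'$ is an iterated extension of trivial line bundles. Hence $H^*(F,\Omega_X^p\otimes L_{s\eta})=0$ for all $p$, and the same holds with a generic $L$ in place of $L_{s\eta}$.

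Every component of a reducible fiber is cut by another component. By Lemma \ref{cut}(2) we can therefore fix an $L$ such that $\Omega^p_X\otimes L$ has no cohomology on $F$ or on any reducible fiber, for all $p$. The sheaves $R^qf_*(\Omega^p_X\otimes L)$ then have finite support, which avoids the reducible fibers. By \eqref{rr} and the Leray spectral sequence,
$$ e(X)=\sum_y e_y,\qquad e_y=\sum_{p,q}(-1)^{p+q}\dim R^qf_*(\Omega^p_X\otimes L)_y, $$
where $y$ runs over the points with irreducible fiber.

For such a $y$, choose $a\in\Lambda^A_\R$ generating a dense subgroup of $\T$. The vector field $Y_a$ vanishes exactly on $Z_y$, and it is non-degenerate in the normal directions. As in \cite{CL}, consider on $U$ the Koszul complex with $\Omega^p_U\otimes L$ in degree $-p$ and differential $\iota_{Y_a}$. In linearizing coordinates one sees that its cohomology sheaf in degree $-p$ is $\Omega^p_{Z_y}\otimes L$. The two spectral sequences for the stalk of its direct image at $y$ have finite-dimensional terms. Comparing Euler characteristics gives
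$$ e_y=\sum_p(-1)^p\chi(Z_y,\Omega^p_{Z_y}\otimes L)=e(Z_y)=e(X_y). \qedhere $$
\end{proof}

\section{Meromorphic functions on $S^6$}

\begin{thm}\label{main}
Let $X$ be a threefold with $b_2(X)=0$ and a non-constant meromorphic function. Then $e(X)=0$ or $e(X)=2$. If $e(X)=2$, then $X$ is a rational homology sphere and there is a fibration $f\colon X\to\CP^1$ with the following properties.
\begin{enumerate}
\item Every meromorphic function on $X$ is a rational function of $f$, and every irreducible divisor lies in a fiber.
\item The smooth fibers are complex two-tori.
\item At most one fiber is reducible, and such a fiber has two components.
\item Exactly one fiber has non-zero Euler characteristic. It is irreducible, and a circle acts holomorphically, with fixed points, on a tube about it.
\item Near any smooth fiber, the four periods $Y_a$ given by a basis of $H_1(F;\Z)$ satisfy no linear relation with constant complex coefficients.
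\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $e(X)\neq0$. By Proposition \ref{sum} and Lemma \ref{fixed}(1) we have $e(X)>0$. On the other hand $e(X)=2-2b_1-b_3$, and $b_3$ is even. So $e(X)=2$ and $b_1=b_3=0$. It follows that $C=\CP^1$, and (1) was established at the start of Section 3.

By Proposition \ref{sum} there is an irreducible fiber $X_0$ with $e(X_0)>0$, and hence with $Z_0\neq\emptyset$. Let $A_0$ be its monodromy and $U_0$ a tube about it. If the smooth fibers were not tori, Lemma \ref{invariants} and Lemma \ref{fixed}(2) would show that $Z_0$ is empty. This proves (2). From now on $\Lambda=H_1(F;\Z)$, and we put $V=H^1(F;\Q)$.

For (3), note that a class in $V^{A_0}$ extends to $U_0^*$ by the Wang sequence. After subtracting a multiple of the class of $d\log z$, it vanishes on the meridian of the single component of $X_0$, and so it extends to $U_0$. By Lemma \ref{fixed}(3), $V^{A_0}$ annihilates $\Lambda_\Q^{A_0}$. These two spaces have the same dimension, so $\dim V^{A_0}\leq2$.

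Let $k$ be the number of critical values and $r_y$ the number of components of $X_y$. We compute the first Betti number of $f^{-1}(C^\circ)$ in two ways. Since $b_1(X)=b_2(X)=0$, it is the sum of the $r_y$ over the critical values. By the Leray spectral sequence it is $k-1+\dim V^{\mathrm{inv}}$, where $V^{\mathrm{inv}}\subset V^{A_0}$ is the space of global invariants. Hence $\sum(r_y-1)\leq1$, which is (3).

For (4), we first show that $e(X_y)$ is always even. Let $\overline U$ be a closed tube about $X_y$. The intersection form on $H_3(\overline U;\Q)$ is skew, so it has even rank. The exact sequence of the pair $(\overline U,\partial U)$ and Lefschetz duality then give
$$ e(X_y)\equiv b_0(\partial U)+b_1(\partial U)+b_2(\partial U)\pmod 2. $$
By the Wang sequence the right side is congruent to $\dim H^2(F;\Q)^A$. The monodromy acts on the six-dimensional space $H^2(F;\Q)$ as an isometry of the intersection form, with determinant one. The fixed space of such an isometry has even dimension, which proves the claim.

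The Euler characteristics of the irreducible fibers are thus even and non-negative, and they add up to $2$. So $X_0$ is the only one which contributes. The sum over all fibers is also $e(X)=2$, so the reducible fiber, if there is one, has Euler characteristic zero. This proves (4).

For (5), let $P\subset\Lambda_\R$ consist of those $a$ for which there is an $a'\in\Lambda_\R$ with $Y_{a'}=iY_a$ identically. It is a local subsystem, with a flat complex structure $a\mapsto a'$. A relation among the periods has the form $Y_a+iY_{a'}=0$ with $a,a'$ real, so we must show that $P=0$.

Suppose that $P\neq0$. The fixed space $P^{A_0}$ is a complex subspace, so it is zero by Lemma \ref{fixed}(2). Thus $A_0-1$ is invertible on $P$, and the invariant covector $\xi$ vanishes on $P$. Since $\xi\neq0$, the quotient $E=\Lambda_\R/P$ has rank two. It maps to the quotient of $f_*T_{X/C}$ by the line bundle spanned by $P$, as in Lemma \ref{harmonic}. Its monodromy preserves orientation and is generated by quasi-unipotent elements, so it has determinant one. It also fixes $\xi$. By Lemma \ref{harmonic} the monodromy of $E$ is trivial, and therefore
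$$ \Lambda_\R=P\oplus\Lambda_\R^{A_0}. $$
But $\xi$ is defined on $U_0$, so it vanishes on the second summand by Lemma \ref{fixed}(3). Hence $\xi|_F=0$, contradicting Lemma \ref{xi}.
\end{proof}

Both values occur. The Calabi--Eckmann threefolds have $e=0$, and the threefolds of \cite{AC} have $e=2$.

\begin{cor}
A complex structure on $S^6$ either has only constant meromorphic functions, or is a fibration by complex two-tori over $\CP^1$ with the properties listed in Theorem \ref{main}.
\end{cor}

The connected sum of $k$ copies of $S^3\times S^3$ has $e=2-2k$. For $k\geq2$ it has complex structures obtained from conifold transitions \cite{Fr,LT}.

\begin{cor}
For $k\geq2$, every complex structure on the connected sum of $k$ copies of $S^3\times S^3$ has only constant meromorphic functions. The same holds for any threefold with $b_2=0$ and $e<0$.
\end{cor}

\section{The fibered structures in the space of complex structures}

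We now use part (5) of Theorem \ref{main} to show that the fibration cannot be destroyed by a small deformation.

\begin{prop}\label{stable}
Let $\pi\colon\cX\to S$ be a proper holomorphic submersion over a polydisc. Suppose that $X=\cX_0$ is diffeomorphic to $S^6$ and has a non-constant meromorphic function, and let $F$ be a smooth fiber of its fibration $f$. After shrinking $S$, there are a neighborhood $\cU$ of $F$ in $\cX$, a disc $\D$, and a proper holomorphic submersion $\cU\to\D\times S$ over $S$ whose fibers are tori. Every $\cX_t$ has a non-constant meromorphic function, and the tori in $\cX_t$ are smooth fibers of its fibration.
\end{prop}

\begin{proof}
Let $U\subset X$ be a tube about $F$. The real four-torus $\T=\Lambda_\R/\Lambda$ acts freely and holomorphically on $U$. The formal completion of $\cX$ along $U$ is described by a Maurer--Cartan series $\varphi\in A^{0,1}(U,T_U)[[t]]$ without constant term. Its functions are the series $u\in C^\infty[[t]]$ with $\bar\partial u=\varphi u$, and gauge equivalent series describe the same completion.

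\emph{The torus action extends formally.} Averaging over $\T$ induces the identity on $H^q(U,\cO)$, since a class is determined by its restrictions to the fibers. The bundle $T_U$ is an equivariant iterated extension of copies of $\cO$. Hence the kernel of averaging on $A^{0,*}(U,T_U)$ is an acyclic complex. Suppose that $\varphi$ is invariant in degrees less than $n$. The Maurer--Cartan equation shows that the non-invariant part of its degree $n$ term is closed. That part is therefore exact, and a gauge transformation of degree $n$ removes it. By induction we may assume that $\varphi$ is $\T$-invariant.

The action now gives commuting $\C[[t]]$-linear derivations $\widehat Y_a$ of the formal functions, for $a\in\Lambda_\C$, which reduce to $Y_a$ at $t=0$. On a small polydisc $W\subset U$ meeting $F$, the ring of formal functions is isomorphic to $\cO(W)[[t]]$, and the $\widehat Y_a$ are formal vector fields.

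\emph{These vector fields have rank two.} Suppose that they have rank three over the field of fractions. This remains true on a general line through the origin of $S$, so we may take $t$ to be a single variable. For a suitable basis of $\Lambda$, the fields $\widehat Y_1,\widehat Y_2,\widehat Y_3$ are independent and $\widehat Y_4=\sum g_j\widehat Y_j$. The $g_j$ are Laurent series in $t$ with meromorphic coefficients. Since the fields commute, every $g_j$ is killed by three independent vector fields, so $g_j\in\C((t))$. Multiplying by a suitable power of $t$ and setting $t=0$, we get a non-trivial constant relation among $Y_1,\dots,Y_4$. This contradicts Theorem \ref{main}(5).

\emph{The function $z$ extends formally.} Renumbering and shrinking, we may assume that $W$ is a polydisc in coordinates $(x_1,x_2,z)$ with $Y_j=\partial/\partial x_j$ for $j=1,2$. Since $\widehat Y_1$ and $\widehat Y_2$ commute, the Poincar\'e lemma gives, one degree at a time, a formal function $\hat z=z+O(t)$ on $W$ killed by both. By the previous step it is killed by all the $\widehat Y_a$. Its coefficients, viewed as smooth functions on $W$, are therefore constant along the fibers of $f$. As $\varphi$ is invariant, $\hat z$ extends to a formal function on a tube about $F$.

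\emph{Convergence.} Let $k=\dim S$. The functions $\hat z,t_1,\dots,t_k$ trivialize the normal bundle of $F$ in $\cX$. They also make the $n$-th infinitesimal neighborhood of $F$ flat over $\C[z,t]/(z,t)^{n+1}$, for every $n$. So they define a formal map from $(\C^{k+1},0)$ to the Douady space $\mathcal D$ of $\cX$ at $[F]$ \cite{Do}. This map is an isomorphism onto the Zariski tangent space $H^0(F,N_{F/\cX})=\C^{k+1}$. Hence $\mathcal D$ is smooth of dimension $k+1$ at $[F]$.

The map from the universal family to $\cX$ is a local biholomorphism along $F$ and is injective on $F$. It therefore identifies a neighborhood of $F$ with a neighborhood $\cU\subset\cX$. The members of the family are tori, and $\pi$ is constant on each of them. This gives the submersion $\cU\to\D\times S$.

Each $\cX_t$ now contains infinitely many irreducible divisors. A compact connected complex manifold with only constant meromorphic functions contains finitely many \cite{Kr}. So Theorem \ref{main} applies to $\cX_t$ and gives a fibration $f_t$. On $\cU\cap\cX_t$, the map $f_t$ factors through a non-constant holomorphic map on $\D$. The fibers of $f_t$ are connected, so this map is injective. Thus each of our tori is a reduced fiber of $f_t$.
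\end{proof}

Let $\cM\subset\cC(S^6)$ be the set of complex structures with a non-constant meromorphic function. For a rational number $d=n/m$, let $\cM_d\subset\cM$ be the subset on which $K_X^m\cong f^*\cO(n)$. This condition depends only on $d$, since the Picard group $H^1(X,\cO)$ is torsion free. The set $\cM_0$ is empty, since a non-zero holomorphic $3$-form would have a non-zero cohomology class. A structure in $\cM$ whose fibers are all irreducible lies in some $\cM_d$, because $K_X$ is the line bundle of a divisor contained in fibers.

\begin{thm}\label{open}
The subset $\cM$ is open in $\cC(S^6)$. Each $\cM_d$ is a union of connected components of $\cC(S^6)$.
\end{thm}

\begin{proof}
By Kuranishi's theorem \cite{Ku}, the complex structures near a given one are isomorphic to members of its Kuranishi family with parameter near the origin. Pull this family back to a resolution of the reduced Kuranishi space, and apply Proposition \ref{stable} at each point over the origin. The resolution is proper and surjective, so $\cM$ is open.

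Any two points of a connected complex space are joined by a chain of holomorphic discs. For the second assertion it therefore suffices to consider a family $\pi\colon\cX\to\Delta$ over a disc, and to show that
$$ I=\{t\in\Delta:\cX_t\in\cM_d\} $$
is open and closed. Suppose that $0$ lies in the closure of $I$. As $n\neq0$, one of the bundles $K^{\pm m}$ has at least two independent sections on $\cX_t$ for all $t\in I$. By semicontinuity the same holds on $X=\cX_0$, so $X\in\cM$. Shrink $\Delta$, take $\cU\to\D\times\Delta$ as in Proposition \ref{stable}, and let $\mathcal F$ be the preimage of $\{0\}\times\Delta$. Then $I$ is the set of $t$ for which
$$ \cL=K_\cX^m\otimes\cO(-n\mathcal F) $$
is trivial on $\cX_t$. Semicontinuity, applied to $\cL$ and $\cL^{-1}$, shows that $0\in I$. It remains to show that $I$ is a neighborhood of $0$.

Put $U=\cU\cap X$. We claim that $H^1(X,\cO)\to H^1(U,\cO)$ is injective. If $\eta$ is in the kernel, then for every $s\in\C$ the sheaf $f_*L_{s\eta}$ has rank one. So $L_{s\eta}$ is the line bundle of a divisor contained in fibers. Such divisors fall into countably many linear equivalence classes, and $\eta\mapsto L_\eta$ is injective. Hence $\eta=0$.

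Now write $\cL=\exp(2\pi i\zeta)$ with $\zeta\in H^1(\cX,\cO)$, so that $\zeta|_X=0$. The bundle $\cL$ is trivial on $\cU$, so $\zeta|_\cU$ is the image of a class in $H^1(\cU;\Z)=H^1(F;\Z)$. That class is zero, since its image in $H^1(F,\cO)$ is zero. Thus $\zeta$ lies in the kernel $\mathcal N$ of $H^1(\cX,\cO)\to H^1(\cU,\cO)$.

By the claim, every element of $\mathcal N$ vanishes on $X$ and so is divisible by $t$. The quotient is again in $\mathcal N$, because $H^1(\cU,\cO)$ is the module of sections of a vector bundle on $\D\times\Delta$ and has no torsion. So $\zeta$ is divisible by every power of $t$. By Krull's theorem its germ in the coherent sheaf $R^1\pi_*\cO$ vanishes at $0$. Hence $\cL$ is trivial over a neighborhood of $0$.
\end{proof}

We do not know whether $\cM$ itself is closed. By Theorem \ref{main}(3), the only structures in $\cM$ which can lie outside every $\cM_d$ are those with a fiber having two components.

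\begin{example}
The singular fibers of the Alp\"oge--Claude threefold are two multiple bielliptic surfaces and a del Pezzo surface of degree six with the opposite sides of its hexagon glued \cite{E}. All three are irreducible, and the same is true for the variants in \cite{V2,V3}. By Theorem \ref{open}, the whole connected component of $\cC(S^6)$ through any of these structures consists of torus fibrations as in Theorem \ref{main}. In particular, no path of complex structures leads from one of them to a structure with only constant meromorphic functions.
\end{example}

\end{document}
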